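# The doubling property of elliptic measure in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient geometric condition for the elliptic measure of a degenerate, possibly non-symmetric, divergence form operator to be doubling. The boundary may have pieces of different dimensions, and we assume no corkscrew balls, Harnack chains, boundary measure, or capacity density condition. The criterion is that the capacity of the complement is doubling and that the boundary can be reached along chains of balls in which the complement has small capacity. It follows that doubling does not depend on the coefficients of the operator. In $\mathbb R^n$ we also characterize the weaker doubling property in which the pole stays outside a large multiple of the ball. In particular, the John hypothesis in the theorem of Aikawa and Hirata can be dropped when the boundary is connected, but not in general.

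**Key words:** elliptic measure, doubling property, degenerate elliptic operators, boundaries of mixed dimension, capacity, semi-uniform domains.

## 1. Motivation and overview of the results

### 1.1. Motivation

Let $\Omega$ be a domain with boundary $\Gamma$. Let $\omega^X$ be the elliptic measure of $L=-\operatorname{div}(w\mathcal A\nabla)$, where $w$ is a weight and $\mathcal A$ is a real, bounded, elliptic matrix. A ball centered on $\Gamma$ will be called a boundary ball. For $\alpha>2$, consider the property that, for some constant $C$,
$$
\omega^X(2B)\le C\,\omega^X(B)\quad\text{for all boundary balls $B$ and all } X\in\Omega\setminus\alpha B. \tag{$D_\alpha$}
$$

David, Feneuil and Mayboroda constructed $\omega^X$ for boundaries of mixed dimension and proved $(D_\alpha)$ for every $\alpha>2$ [DFM, Theorem 1.14 and Section 15]. Besides doubling and Poincaré conditions on $w$, they assume corkscrew balls, Harnack chains, and a doubling measure on $\Gamma$ whose growth is tied to that of $w\,dx$. The last assumption makes $\Gamma$ thick in the sense of capacity.

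None of these three assumptions is necessary for doubling. We replace them by a condition that is necessary and sufficient.

### 1.2. Historical comments

Doubling goes back to [CFMS] and [JK] for Lipschitz and NTA domains, and to [FJK] for degenerate operators. Two later lines of work come closest to ours.

The first concerns the Laplacian under the capacity density condition (CDC). Aikawa and Hirata [AH] proved that a John domain with the CDC satisfies $(D_\alpha)$ for some $\alpha$ if and only if it is *semi-uniform*. This means that each $x\in\Omega$ is joined to each $\xi\in\Gamma$ by a cigar curve of length $\lesssim|x-\xi|$. Azzam [Az, Theorem I] removed the John hypothesis for a stronger notion of doubling, which follows from (b) in Theorem 1.1 below. He explains that his initial aim was to keep the definition of [AH], and that this proved difficult.

The second concerns symmetric diffusions in uniform domains. Kajino and Murugan [KM] obtain doubling under the CDC. Cao and Chen [CC] drop the CDC and show that, in a uniform domain, doubling of harmonic measure is equivalent to doubling of a relative capacity. Our condition (C1) is a version of theirs.

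We also mention Mandô [Ma], who studies boundary value problems in the setting of [DFM] without Harnack chains. We know of no earlier characterization of doubling that dispenses with both the CDC and uniformity.

### 1.3. Outline of the assumptions and results

The domain $\Omega$ lies in an ambient space $\mathbb X$ on which $dm=w\,dx$ is doubling and satisfies a Poincaré inequality. One may take $\mathbb X=\mathbb R^n$; the setting of [DFM] corresponds to $\mathbb X=\overline\Omega$. A ball is *$\eta$-clear* if the complement of $\Omega$ has relative capacity at most $\eta$ in it. Roughly, our conditions are as follows; Section 2 has the precise statements.

- (C1) The capacity of $B\setminus\Omega$ is doubling on boundary balls.
- (C2) Every clear ball is joined, by a chain of clear balls, to a large clear ball inside any boundary ball of comparable size and distance.
- (C3) The same holds for those clear balls that are already joined to a small neighborhood of the boundary point, and such balls exist at all scales.

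**Theorem 1.1.** *There is $\eta_0>0$, depending only on the ambient space, such that the following are equivalent.*

*(a) $(D_\alpha)$ holds for every $\alpha>2$.*

*(b) For every $\beta>0$ there is $C_\beta$ such that $\omega^X(2B)\le C_\beta\,\omega^X(B)$ whenever $B$ is a boundary ball of radius $r$ and $\operatorname{dist}(X,\Gamma\cap2B)\ge\beta r$.*

*(c) (C1) holds, and (C2) holds for some $\eta\in(0,\eta_0]$.*

*(d) (C1) holds, and (C2) holds for every $\eta\in(0,\eta_0]$.*

**Theorem 1.2.** *Let $\mathbb X=\mathbb R^n$ with the Euclidean distance. The following are equivalent.*

*(a) $(D_\alpha)$ holds for some $\alpha>2$.*

*(b) (C1) holds, and there is $A\ge2$ such that (C3) holds for all sufficiently small $\eta$.*

*If $\Gamma$ is connected and $\operatorname{diam}\Gamma=\operatorname{diam}\Omega$, these conditions are also equivalent to those of Theorem 1.1.*

The geometric conditions do not involve $\mathcal A$. So, for a given weight, **each of the two doubling properties holds either for all operators or for none**. In Theorem 1.2 the value of $\alpha$ that we obtain depends on the ellipticity constant.

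**Corollary 1.3.** *Let $w=1$, let $\Omega\subset\mathbb R^n$ satisfy the CDC, and let $L$ be any uniformly elliptic operator in divergence form.*

*(i) $(D_\alpha)$ holds for every $\alpha>2$ if and only if $\Omega$ is semi-uniform.*

*(ii) If $\Gamma$ is connected, $(D_\alpha)$ for one $\alpha$ already implies that $\Omega$ is semi-uniform.*

*(iii) Statement (ii) is false without connectedness, even for bounded domains.*

The comparison principle fails in our generality, for instance in a slit disc, so the argument of [DFM] is not available. We instead factor elliptic measure as a capacity times the supremum of a Green potential (Section 4). Section 5 studies potentials on clear balls, and Section 6 deduces doubling from the geometry. For the converse, Section 7 produces a chain of clear balls from a lower bound on a potential, and Section 8 applies it. Theorem 1.2 is proved in Section 9.

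Several tools are borrowed. Treating sets of small relative capacity as negligible is an idea of Molchanov and Maz'ya (see [Mz]). Lemma 5.2 uses Moser's logarithmic test function. Lemma 5.5 uses a point-selection argument in the style of Krylov and Safonov; compare [DS]. Section 7 uses the Lipschitz truncation of [AF], with the level chosen as in [DMS].

## 2. The assumptions

Let $n\ge2$ and let $\mathbb X$ be the closure of a domain $G\subset\mathbb R^n$. We equip $\mathbb X$ with a geodesic distance $d$ comparable to the Euclidean one, and with a measure $dm=\mathbf 1_Gw\,dx$, where $w>0$. Balls are open balls of $(\mathbb X,d)$ with a specified center and radius. We write $\langle f\rangle_B$ for the $m$-average of $f$ on $B$. For all balls $B$ of radius $r$ and all Lipschitz functions $f$, we assume
$$m(2B)\le C\,m(B)<\infty, \tag{A1}$$
$$\int_B|f-\langle f\rangle_B|^2\,dm\le Cr^2\int_B|\nabla f|^2\,dm. \tag{A2}$$
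A constant is *structural* if it depends only on $n$, on the comparison between the two distances, and on (A1)–(A2).

Let $\Omega\subset\mathbb X$ be connected and relatively open, with nonempty relative boundary $\Gamma$. The matrix $\mathcal A$ is measurable and need not be symmetric. We extend it by the identity outside $\Omega$.

Let $W$ be the completion of $\operatorname{Lip}_c(\mathbb X)$ for the norm $(\int f^2+|\nabla f|^2\,dm)^{1/2}$. Its elements are taken quasi-continuous, and "q.e." means quasi-everywhere. For a ball $B$ of radius $r$, set
$$
\operatorname{cap}(B)=\inf\Big\{\int\big(|\nabla\psi|^2+r^{-2}\psi^2\big)dm:\ \psi\in W,\ \psi\ge1\text{ q.e. on }B\setminus\Omega\Big\},
\qquad \kappa(B)=\frac{r^2\operatorname{cap}(B)}{m(B)}. \tag{2.1}
$$
Competitors may be taken with $0\le\psi\le1$. If $B'\subset B$ has radius $r'\le r$, the definition gives
$$
r'^2\operatorname{cap}(B')\le r^2\operatorname{cap}(B),\qquad \frac{m(B\setminus\Omega)}{m(B)}\le\kappa(B)\le C. \tag{2.2}
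$$

We assume that $\operatorname{cap}(B)>0$ for all boundary balls. This is only a normalization: the boundary points where it fails form a polar set, which can be added to $\Omega$ without changing $\omega^X$. By the CDC we mean that $\kappa(B)\gtrsim1$ for boundary balls of radius at most $\operatorname{diam}\Omega$.

**Definition 2.3.** Let $0<\eta<1$.

- A ball $B$ is *$\eta$-clear* if $\kappa(B)\le\eta$.
- An *$\eta$-chain* is a finite sequence of $\eta$-clear balls $B(y_i,r_i)$ such that $\frac12\le r_{i+1}/r_i\le2$ and $d(y_i,y_{i+1})\le\frac14\min(r_i,r_{i+1})$. Its *length* is the number of balls.
- A *$c$-corkscrew* for $B(\xi,r)$ is an $\eta^2$-clear ball contained in $B(\xi,r)$, with radius in $[cr,r]$.

Here are the conditions of Theorem 1.1.

**(C1)** There is $C$ such that $\operatorname{cap}(2B)\le C\operatorname{cap}(B)$ for all boundary balls of radius at most $\operatorname{diam}\Omega$.

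**(C2)** There are $c\in(0,1)$ and a function $N$ with the following property. Let $P=B(x,s)$ be $\eta^2$-clear, let $\xi\in\Gamma$, and put $R=d(x,\xi)$. If $\Lambda\geq 1$ and $s,r\in[R/\Lambda,R]$, then an $\eta$-chain of length at most $N(\Lambda)$ joins $P$ to a $c$-corkscrew for $B(\xi,r)$.

It matters that $c$ does not depend on $\Lambda$.

The last condition involves a second parameter $A\ge2$. Say that $P=B(x,s)$ *$\Lambda$-approaches* $\xi$ if, with $R=d(x,\xi)$, the ball $P$ is $\eta^2$-clear, $s\in[R/\Lambda,R]$, and an $\eta$-chain of length at most $\Lambda$ joins $P$ to a ball contained in $B(\xi,R/A)$.

**(C3)** There are $c\in(0,1)$, $\Lambda_0\ge1$ and a function $N$ such that:

(i) if $P$ $\Lambda$-approaches $\xi\in\Gamma$, then the conclusion of (C2) holds for all $r\in[R/\Lambda,R]$;

(ii) for all $\xi\in\Gamma$ and $0<R_0<\operatorname{diam}\Omega$, some ball $B(x,s)$ with $R_0/\Lambda_0\le d(x,\xi)\le R_0$ and $s\le d(x,\xi)/2$ $\Lambda_0$-approaches $\xi$.

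Implicit constants may depend on the structure, on the ellipticity of $\mathcal A$, on $\eta$, and on the constants in the conditions being assumed. Further dependence is indicated. A *cutoff for $(B,B')$* is a standard Lipschitz cutoff, equal to $1$ on $B$ and compactly supported in the larger concentric ball $B'$.

## 3. Some examples

### 3.1. Boundaries of mixed dimension

Assume the conditions (H1), (H2), (H4) and (H6) of [DFM], and take $\mathbb X=\overline\Omega$ with its length metric. Then (A1) follows from (H4). Condition (A2) follows from the Poincaré inequality on tents in [DFM, Section 5], since in a geodesic space the dilation of the ball can be removed [HK]. The boundary measure enters that section only through dyadic cubes, and $\Gamma$ always carries a doubling measure [LS].

Condition (C2) holds for small $\eta$. Indeed, $\frac12P$ contains a ball of comparable radius whose double lies in $\Omega$. By (2.2), an $\eta$-chain inside $P$ leads to this ball, and an ordinary Harnack chain does the rest. So in this setting doubling is equivalent to (C1).

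If (H3) and (H5) also hold, apply the boundary Poincaré inequality of [DFM, Section 7] to $\theta(1-\psi)$, where $\psi$ is a competitor in (2.1) and $\theta$ is a cutoff for $(\frac12B,B)$. This gives the CDC, hence (C1). Our elliptic measure is then that of [DFM]: the functions $u_j-f$ of Section 4 are bounded in their Hilbert space $W_0$, so $u_f$ is their Lax–Milgram solution. By (6.3) below and a covering argument, doubling also holds for Euclidean balls. Thus Theorem 1.1 contains the doubling theorem of [DFM].

### 3.2. Semi-uniform domains

Let $\mathbb X=\mathbb R^n$ and $w=1$, and assume the CDC. Then (C1) holds. For small $\eta$, (2.2) shows that $\frac12B\subset\Omega$ whenever $B$ is $\eta$-clear, so our chains are essentially Harnack chains.

If $\Omega$ is semi-uniform, follow a cigar curve from $x$ to $\xi$ until the remaining length is $r/2$. This gives (C2). Conversely, (a) of Theorem 1.1 for $L$ implies (b) for the Laplacian, and then $\Omega$ is semi-uniform by [Az, Theorem I]. This proves Corollary 1.3(i).

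Here the CDC forces $\operatorname{diam}\Gamma=\operatorname{diam}\Omega$, so (ii) follows from Theorem 1.2. Condition (C2) is modeled on the description of semi-uniformity by Harnack chains in [Az, Section 2].

### 3.3. A domain without corkscrew balls

Let $\Omega=\mathbb R^3\setminus\bigcup_{k\in\mathbb Z^3}\overline B(k,b_k)$, where $b_k=b(1+|k|)^{-2}$ and $b$ is small, and let $w=1$. Both the CDC and the usual corkscrew condition fail.

For $\xi\in\partial B(k,b_k)$, the capacity of $B(\xi,r)$ is comparable to $\min(r,b_k)$ if $r\le1$, and to $br^3(r+|k|)^{-2}$ if $r\ge1$. The upper bound follows from subadditivity. For the lower bound when $r\ge1$, the sum of the equilibrium measures of the holes in the ball has energy at most a constant times its mass. Hence (C1) holds.

Below the unit scale, $\Omega$ has corkscrew balls and Harnack chains with constants independent of $b$. Fix $\eta$ accordingly, as in 3.1. Every ball of radius at least $1/100$ has $\kappa\lesssim b$, so it is $\eta^2$-clear when $b$ is small. Ordinary chains below that radius and arbitrary chains above it give (C2). So the elliptic measure of every uniformly elliptic operator in $\Omega$ is doubling.

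### 3.4. Nearly closed rooms

For $k\ge1$ let $r_k=2^{-k}/10$ and $Q_k=B(2^{-k}e_n,r_k)$, and choose $p_k\in\partial Q_k$. Take $w=1$ and
$$\Omega=B(e_n,1)\setminus\bigcup_k\big(\partial Q_k\setminus B(p_k,r_k/k)\big).$$
This domain satisfies the CDC. It is not semi-uniform, since a curve from the center of $Q_k$ to $0$ must use an opening of size $r_k/k$.

We check (C3) with $A=3$ and $\eta$ small. The domain $\Omega_0=B(e_n,1)\setminus\bigcup_k\overline{Q_k}$ is uniform and $\Gamma\subset\partial\Omega_0$, which gives (ii).

For (i), consider the chain by which $P$ approaches $\xi$. If one of its centers lies in $\overline{\Omega_0}$, we continue from that ball by a Harnack chain in $\Omega_0$. Otherwise all the centers lie in a single $Q_k$. Then
$$\operatorname{dist}(\xi,Q_k)\le R/3\le\big(2r_k+\operatorname{dist}(\xi,Q_k)\big)/3,$$
which forces $\xi\in\partial Q_k$, and we use a Harnack chain in $Q_k$. Theorem 1.2 now gives Corollary 1.3(iii).

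## 4. Elliptic measure and Green potentials

Set $a(u,v)=\int\mathcal A\nabla u\cdot\nabla v\,dm$. Unless $L$ is mentioned, solutions refer to the adjoint operator. Thus $u\in W_{loc}(U)$ is a subsolution in an open set $U\subset\mathbb X$ if $a(v,u)\le0$ for all $0\le v\in W$ with compact support in $U$.

We use three known consequences of (A1)–(A2).

**(F1)** The gradient is closable, and $\int|\nabla f|^2dm$ is a regular strongly local Dirichlet form with domain $W$. The product and chain rules hold, and $\nabla f=0$ a.e. on each level set of $f$. The closure $W_0(U)$ of $\operatorname{Lip}_c(U)$ consists of the $f\in W$ that vanish q.e. off $U$. See [FHK], [FOT], [HKST].

**(F2)** The De Giorgi–Nash–Moser theory holds in open subsets of $\mathbb X$, for $L$ and its adjoint; see [KS], which uses only Caccioppoli inequalities. Nonnegative subsolutions are locally bounded, solutions are continuous, and nonnegative solutions in $2B$ satisfy Harnack's inequality in $B$. For some $q\in(0,\frac12]$, nonnegative supersolutions in $2B$ satisfy $\langle u^q\rangle_B^{1/q}\lesssim\operatorname{ess\,inf}_Bu$.

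**(F3)** For $f\in W$ there is $H\ge0$ such that $\|H\|_2\lesssim\|\nabla f\|_2$ and
$$|f(y)-f(z)|\le d(y,z)\big(H(y)+H(z)\big)$$
outside a null set. Indeed, a $p$-Poincaré inequality holds for some $p<2$ by [KZ]. One then takes $H=C(\mathcal M|\nabla f|^p)^{1/p}$, where $\mathcal M$ is the maximal operator [HK].

We also need Maz'ya's inequality.

**Lemma 4.1.** *If $B$ has radius $r$ and $f\in W_{loc}(\mathbb X)$ vanishes q.e. on $B\setminus\Omega$, then*
$$\kappa(B)\int_{2B}f^2\,dm\le Cr^2\int_{2B}|\nabla f|^2\,dm,$$
*with a structural constant $C$.*

*Proof.* Let $t=\langle f\rangle_{2B}$ and let $\theta$ be a cutoff for $(B,2B)$. If $t\ne0$, then $\theta(1-f/t)$ is a competitor in (2.1). By (A2), $t^2\operatorname{cap}(B)\le C\int_{2B}|\nabla f|^2dm$. Now use (A2) again, together with $\kappa(B)\le C$. ∎

Fix $o\in\Gamma$ and set $\Omega_j=\Omega\cap B(o,j)$. By Lemma 4.1, $a$ is coercive on $W_0(\Omega_j)$. For $f\in\operatorname{Lip}_c(\mathbb X)$, let $u_j\in f+W_0(\Omega_j)$ solve $Lu_j=0$ in $\Omega_j$.

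If $f\ge0$, the maximum principle shows that the $u_j$ are nonnegative and eventually nondecreasing in $j$. So $u_f=\lim u_j$ exists for every $f$, and $|u_f|\le\sup_\Gamma|f|$ in $\Omega$. The *elliptic measure* is defined by $u_f(X)=\int_\Gamma f\,d\omega^X$. By Harnack's inequality, $\omega^Y\approx\omega^X$ when $d(X,Y)<\operatorname{dist}(X,\Gamma)/2$.

A *source* is a bounded function $h\ge0$, not a.e. zero, that has bounded support and vanishes off $\Omega$. Let $g_j\in W_0(\Omega_j)$ satisfy $a(v,g_j)=\int hv\,dm$ for all $v\in W_0(\Omega_j)$. If $h$ vanishes outside a ball $B$ of radius $r$, then testing with $g_j$ and using Lemma 4.1 gives
$$\|\nabla g_j\|_2\lesssim r\,\kappa(B)^{-1/2}\|h\|_2. \tag{4.2}$$
The $g_j$ are nonnegative. They increase to a function $g\in W_{loc}(\mathbb X)$, with $\nabla g\in L^2$, which vanishes q.e. off $\Omega$. We call $g$ the *potential* of $h$, and we always write
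$$\nu=\int h(X)\,\omega^X\,dm(X),\qquad S(B)=\operatorname*{ess\,sup}_Bg .$$

Since $a(u_j,g_j)=0$, we have $\int h(u_j-f)\,dm=-a(f,g_j)$. Positivity of $u_j$, and passage to the limit, give
$$a(f,g_j)\le\int fh\,dm\quad\text{for } f\ge0, \tag{4.3}$$
$$\int f\,d\nu=\int fh\,dm-a(f,g). \tag{4.4}$$
Both statements extend from $\operatorname{Lip}_c(\mathbb X)$ to $W$. For (4.4), this is because $\nu$ has finite energy; in particular $\nu$ charges no polar set [FOT, Section 2.2].

Thus $g$ is a positive supersolution in $\Omega$. In any open set where $h=0$, it is a subsolution, and it is a continuous solution away from $\Gamma$.

We shall use the following maximum principle. If $U$ is bounded and open, $h=0$ near $\overline U$, and $\partial U\cap\Gamma=\emptyset$, then $g\le\max_{\partial U}g$ a.e. in $U$. To see this, take $f=(g-t)_+\mathbf 1_U$ in (4.4), with $t>\max_{\partial U}g$.

The next lemma is a form of the classical comparison between elliptic measure and the Green function [CFMS] that needs no geometric assumption.

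**Lemma 4.5.** *If $B$ is a boundary ball and $h=0$ in $4B$, then*
$$\nu(B)\lesssim\operatorname{cap}(B)\,S(2B)\qquad\text{and}\qquad\operatorname{cap}(B)\,S(B)\lesssim\nu(2B).$$

*Proof.* Multiply a nearly optimal competitor by a cutoff for $(B,2B)$. We obtain $\psi$, equal to $1$ q.e. on $B\setminus\Omega$, with $\|\nabla\psi\|_2^2\lesssim\operatorname{cap}(B)$. Taking $f=\psi^2g$ in (4.4) gives $\|\psi\nabla g\|_2\lesssim S(2B)\|\nabla\psi\|_2$. Taking $f=\psi^2$ then gives
$$\nu(B)\le-a(\psi^2,g)\lesssim S(2B)\|\nabla\psi\|_2^2 .$$

For the second estimate, let $r$ be the radius of $B$. Since $\mathbb X\ne4B$, the set $4B\setminus2B$ contains a ball of radius $r$. So (A2) yields $\|f\|_2\lesssim r\|\nabla f\|_2$ on $W_0(2B)$.

Let $v\in W_0(2B)$ be such that $g+v$ is a solution in $2B$. By (4.4), $a(f,v)=\int f\,d\nu$ for $f\in W_0(2B)$, so $v\ge0$. By Harnack's inequality, $g+v\ge t$ on $B$ for some $t\approx S(B)$. Hence $f=\min(v,t)$ equals $t$ q.e. on $B\setminus\Omega$, and
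$$t^2\operatorname{cap}(B)\lesssim\|\nabla f\|_2^2\lesssim a(f,v)\le t\,\nu(2B).\qquad∎$$

**Corollary 4.6.** *Assume $(D_\alpha)$. If $B$ is a boundary ball and $h=0$ in $2\alpha B$, then*
$$\operatorname{cap}(B)\lesssim\operatorname{cap}(\tfrac12B)\qquad\text{and}\qquad S(B)\lesssim S(\tfrac12B).$$

*Proof.* By Lemma 4.5, $(D_\alpha)$ and (2.2),
$$\operatorname{cap}(B)S(B)\lesssim\nu(2B)\lesssim\nu(\tfrac14B)\lesssim\operatorname{cap}(\tfrac12B)\,S(\tfrac12B).$$
All the factors are positive and finite. We conclude because $\operatorname{cap}(\frac12B)\le4\operatorname{cap}(B)$ and $S(\frac12B)\le S(B)$. ∎

## 5. Clear balls and their properties

From now on $\eta\le\eta_0$, where the structural constant $\eta_0$ is small enough for the next two lemmas.

**Lemma 5.1.** *Let $P=B(x,s)$ be $\eta^2$-clear. Every ball contained in $P$ with radius in $[s/100,s]$ is $\eta$-clear. Moreover, there is a measurable set $P^\flat\subset\Omega\cap\frac12P$ with*
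$$m(\tfrac12P\setminus P^\flat)\le\tfrac1{10}\,m(\tfrac1{100}P)$$
*such that, for $y\in P^\flat$ and $0<\varepsilon\le s/2$, an $\eta$-chain of length $\lesssim\log(s/\varepsilon)$ joins $P$ to $B(y,\varepsilon)$.*

*Proof.* The first assertion follows from (2.2) and (A1). Choose a competitor $\psi$ for $P$ such that $e=s^2|\nabla\psi|^2+\psi^2$ has integral at most $2\eta^2m(P)$. For a small structural $c_1$, put
$$P^\flat=\{y\in\Omega\cap\tfrac12P:\ \mathcal Me(y)\le c_1\eta\}.$$
By (2.2) and the weak type estimate, $m(\frac12P\setminus P^\flat)\le Cc_1^{-1}\eta\, m(P)$. This is small enough if $\eta_0$ is.

Let $y\in P^\flat$ and $B=B(y,\rho)$, with $\rho\le s/2$. Then $\langle(1-\psi)^2\rangle_{2B}\ge\frac14$. Lemma 4.1, applied to $1-\psi$, gives
$$\kappa(B)\le C\rho^2\langle|\nabla\psi|^2\rangle_{2B}\le Cc_1\eta\le\eta .$$
To form the chain, halve $P$, move its center to $y$ along a geodesic, and then shrink the ball. ∎

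Harnack's inequality fails in a clear ball, since the ball may meet $\Gamma$. It survives for medians. For $u\ge0$ on $\Omega$, extended by zero, define the *level* of $u$ on $B$ by
$$\ell(u,B)=\sup\big\{t:\ m(\tfrac12B\cap\{u\ge t\})\ge\tfrac12m(\tfrac12B)\big\}.$$
A potential has positive level on every $\eta_0$-clear ball.

**Lemma 5.2.** *(i) There is $K_0$ such that $\ell(u,B)\le K_0\,\ell(u,B')$ whenever $u\ge0$ is a supersolution in $\Omega$ and $B,B'$ are consecutive balls of an $\eta$-chain.*

*(ii) Let $P=B(x,s)$ be $\eta^2$-clear, let $Z=P^\flat\cap\frac1{100}P$, and let $g$ be the potential of $\mathbf 1_Z$. Then $\ell(g,P)\gtrsim s^2$.*

*Proof.* By (F2) we may assume $u>0$ in $\Omega$. Test with $\varphi^2/(u+\tau)$, where $\varphi\in\operatorname{Lip}_c(\Omega)$, and let $\tau\to0$. We get
$$\int_\Omega\varphi^2\frac{|\nabla u|^2}{u^2}\,dm+\int_\Omega\frac{h\varphi^2}{u}\,dm\lesssim\int|\nabla\varphi|^2\,dm. \tag{5.3}$$
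Here $h$ is the source when $u$ is a potential; otherwise we omit that term. By Fatou's lemma, (5.3) extends to $\varphi\in W_0(\Omega)$.

Fix a structural $\beta\in(0,\frac1{10})$ such that, for any ball $B$ of radius $r$, balls of radius at least $r/100$ centered in $\frac12B$ have measure at least $10\beta\, m(\frac12B)$. We claim that if $\eta_0$ is small and $K$ is large, then for every $\eta_0$-clear $B$ and every $t>0$,
$$\{u\ge t\}\ \text{ and }\ \{u\le t/K\}\ \text{ cannot both fill a proportion $\beta$ of }\tfrac12B. \tag{5.4}$$

Take a competitor $\psi$ with $\int(r^2|\nabla\psi|^2+\psi^2)dm\le2\eta_0m(B)$ and a cutoff $\theta$ for $(\frac12B,B)$. Then $\varphi=\theta(1-\psi)$ lies in $W_0(\Omega)$, and $\|\nabla\varphi\|_2^2\le Cr^{-2}m(B)$. Put
$$f=\min\big\{1,\ \log_+(Ku/t)/\log K\big\}.$$
By (5.3) and approximation of $\varphi$, we have $f\varphi\in W$. On $\frac12B$ we have $\nabla(f\varphi)=\varphi\nabla f-f\nabla\psi$ and $|f-f\varphi|\le\psi$. So (A2) and (5.3) bound the variance of $f$ on $\frac12B$ by
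$$C\eta_0+C'(\log K)^{-2},$$
where $C$ is structural. If (5.4) failed, this variance would be at least $\beta/2$. The claim follows.

For (i), let $t=\ell(u,B)$. The balls $\frac12B$ and $\frac12B'$ contain a common ball, namely one quarter of the smaller of $B$ and $B'$. By (5.4) in $B$, $u>t/K$ on most of this common ball. By (5.4) in $B'$, $\ell(u,B')\ge t/K^2$.

For (ii), use the same $\varphi$ with $B=P$. We have $m(Z)\ge9\beta\,m(\frac12P)$, and $\varphi\ge\frac12$ on at least half of $Z$ if $\eta_0$ is small. The second term of (5.3) and Chebyshev's inequality give $g\gtrsim s^2$ on a quarter of $Z$. Now apply (5.4). ∎

The last lemma of this section finds clear balls on which a potential is large. It holds in every domain.

**Lemma 5.5.** *Let $N\ge1$, let $B=B(\zeta,r)$ be a boundary ball, and suppose that $h=0$ in $4B$. There is an $\eta^2$-clear ball $P\subset2B$, of radius $s\le r/N$, such that*
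$$(s/r)^N\,\ell(g,P)\gtrsim_N S(B).$$

*Proof.* Put $e(y)=2r-d(y,\zeta)$ and $M=\sup_{\Omega\cap2B}e^Ng$, so that $r^NS(B)\le M<\infty$. Let $\tau\in(0,\frac1{10})$ be small. Choose $y\in\Omega\cap2B$ with $e(y)^Ng(y)\ge(1-\tau)M$, and set
$$s=\frac{\tau e(y)}{4N},\qquad P=B(y,s).$$
On $4P$ we have $e^N\ge(1-\tau)e(y)^N$, hence $g\le(1+3\tau)g(y)$.

The function $u=1+4\tau-g/g(y)$ is therefore a supersolution in $4P$, with $\tau\le u\le2$. It is at least $1$ q.e. off $\Omega$. It is continuous at $y$, where it equals $4\tau$. By (F2), $\langle u^{1/2}\rangle_{2P}\le C\tau^q$.

Let $\theta$ be a cutoff for $(P,2P)$. Testing with $\theta^2u^{-1/2}$ gives
$$\int\theta^2u^{-3/2}|\nabla u|^2\,dm\le C\int|\nabla\theta|^2u^{1/2}\,dm .$$
Since $\theta u$ is a competitor for $P$, we obtain $\kappa(P)\le C\tau^q$. For small $\tau$, the ball $P$ is thus $\eta^2$-clear, and $u\le\frac12$ on at least half of $\frac12P$. So $\ell(g,P)\ge g(y)/2$, and the lemma follows from the choice of $y$. ∎

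## 6. From the geometry to doubling

We first enlarge the ball of Lemma 5.5. The outcome is a capacitary version of what is called the lesser Carleson estimate in [Az].

**Lemma 6.1.** *Suppose that there are $\lambda,K\ge2$ such that every potential has the following property.*

**(6.2)** *If $P=B(y,s)$ is $\eta^2$-clear and $h=0$ in $\lambda P$, then $\lambda P$ contains an $\eta^2$-clear ball $P'$, with radius in $[2s,\lambda s]$, such that $\ell(g,P')\ge\ell(g,P)/K$.*

*Let $B$ be a boundary ball of radius $r$, with $h=0$ in $4B$. Then there is an $\eta^2$-clear ball $P\subset3B$, with radius in $[r/(10\lambda),r/10]$, such that $\ell(g,P)\gtrsim S(B)$.*

*Proof.* Let $P_0$ be given by Lemma 5.5 with $N=\max(10\lambda,\log_2K)$. As long as the radius $s_k$ of $P_k$ is at most $r/(10\lambda)$, apply (6.2) to obtain $P_{k+1}$. This is allowed because the radii at least double, so that $\lambda\sum_{i\le k}s_i\le r/5$ and $\lambda P_k\subset3B$.

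When the process stops, $r/(10\lambda)<s_k\le r/10$ and $2^k\le r/s_0$. Hence
$$\ell(g,P_k)\ge2^{-kN}\ell(g,P_0)\ge(s_0/r)^N\ell(g,P_0)\gtrsim S(B).\qquad∎$$

**Proof that (c) implies (b) in Theorem 1.1.** We check (6.2) with $\lambda=16/c$. Let $T=2s/c$, so that $\lambda P=B(y,8T)$.

Suppose first that some $\xi\in\Gamma$ satisfies $T\le d(y,\xi)\le7T$. By (C2) with $\Lambda=14/c$, a chain of bounded length joins $P$ to a $c$-corkscrew $P'$ for $B(\xi,T)$. Lemma 5.2(i) compares the levels.

Otherwise, the maximum principle in $B(y,4T)$ gives $y'$ with $d(y,y')=4T$ and $g(y')\ge\ell(g,P)>0$. The ball $B(y',3T)$ is connected, misses $\Gamma$ and meets $\Omega$, so it lies in $\Omega$. By Harnack's inequality we can take $P'=B(y',T)$. This proves (6.2).

Now let $\zeta,\xi\in\Gamma$ satisfy $d(\zeta,\xi)\le\Lambda\rho$. We claim that
$$\omega^X(B(\zeta,\rho))\lesssim_\Lambda\omega^X(B(\xi,\rho))\quad\text{for }X\in\Omega\setminus\big(B(\zeta,9\rho)\cup B(\xi,9\rho)\big). \tag{6.3}$$
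Let $h$ be the normalized indicator of a very small ball around $X$, so that $\nu\approx\omega^X$. Lemma 6.1, applied to $B(\zeta,2\rho)$, gives an $\eta^2$-clear ball $P=B(y,s)\subset B(\zeta,6\rho)$ with $\rho\lesssim s\le\rho/5$ and $\ell(g,P)\gtrsim S(B(\zeta,2\rho))$.

If $\xi\in P$, then $P\subset B(\xi,\rho/2)$. If not, (C2) joins $P$ to a ball contained in $B(\xi,s)$ by a chain of length $\lesssim_\Lambda1$. In both cases
$$S(B(\zeta,2\rho))\lesssim_\Lambda S(B(\xi,\rho/2)).$$
Also, $\operatorname{cap}(B(\zeta,\rho))\lesssim_\Lambda\operatorname{cap}(B(\xi,\rho/2))$ by (2.2) and (C1). The two estimates of Lemma 4.5 now give (6.3).

To obtain (b), put $\rho=\min(1,\beta/9)\,r$. Cover $\Gamma\cap2B$ by boundedly many balls of radius $\rho$ centered in $\Gamma\cap2B$, and apply (6.3) to each, with $\xi$ the center of $B$. ∎

## 7. Construction of chains

The converse rests on the following lemma. It says that a subsolution of bounded energy cannot be large on a set unless clear balls join that set to its source.

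**Lemma 7.1.** *Given $\eta>0$ and $M\ge1$, there is $\varepsilon_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. Let $B_0=B(x,1)$ have measure $1$, and let $Z,Z'\subset B_0$ have measure at least $1/M$. Let $0\le g\in W_0(\Omega)$ satisfy $\|\nabla g\|_2\le M$, $g\ge1/M$ on $Z'$, and*
$$a(v,g)\le M\Big(\int_Z(v^2+|\nabla v|^2)\,dm\Big)^{1/2}\quad\text{for all }0\le v\in W. \tag{7.2}$$
*Then there are points $y_0\in Z'$, $y_1,\dots,y_k$, and $y_{k+1}\in Z$ such that, for $0\le i\le k$, the ball $B(y_i,\varepsilon)$ is $\eta$-clear and $d(y_i,y_{i+1})<\varepsilon/4$. Moreover $k\lesssim_{M,\varepsilon}1$.*

*Proof.* Let $J$ be a large integer, and put $\varepsilon_0=4^{-J}J^{-1/2}$. In this proof, implicit constants may depend on $\eta$ and $M$, but not on $J$ or $\varepsilon$.

By the pigeonhole principle, there is $T\in\{2,4,\dots,2^J\}$ such that, with $B_1=B(x,T)$,
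$$\int_{2B_1\setminus B_1}|\nabla g|^2\,dm\lesssim1/J. \tag{7.3}$$
Call $y$ *free* if $B(y,\varepsilon)$ is $\eta$-clear. Let $U$ be the set of endpoints of the finite sequences of free points of $2B_1$ that start in $Z'$ and have steps shorter than $\varepsilon/4$.

If $\operatorname{dist}(U,Z)<\varepsilon/4$, we are done. Indeed, nonconsecutive points of a shortest such sequence are $\varepsilon/4$-separated, so (A1) bounds its length in terms of $T/\varepsilon$. We assume that $\operatorname{dist}(U,Z)\ge\varepsilon/4$ and derive a contradiction for large $J$.

**Step 1: cutting $g$ along the edge of $U$.** Let $\chi=(1-4\operatorname{dist}(\cdot,U)/\varepsilon)_+$, with $\chi=0$ if $U$ is empty. Then $\chi=0$ on $Z$. By the definition of $U$, the set
$$E=\{y\in2B_1:0<\chi(y)<1\}\cup\{y\in Z':\chi(y)<1\}$$
contains no free point. Cover $E$ by balls of radius $\varepsilon$ centered at $\varepsilon$-separated points of $E$, and apply Lemma 4.1 to each. By bounded overlap,
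$$\int_Eg^2\,dm\lesssim\varepsilon^2. \tag{7.4}$$

We have $|\nabla\chi|\lesssim\varepsilon^{-1}\mathbf 1_E$ a.e. in $2B_1$. So $f_0=\chi g$ and $f_1=(1-\chi)g$ satisfy
$$\int_{2B_1}|\nabla f_i|^2\,dm\lesssim1,\qquad\int_{2B_1}\min(f_0,f_1)^2\,dm\lesssim\varepsilon^2 .$$
If $t_i=\langle f_i\rangle_{2B_1}$, then
$$\min(t_0,t_1)\le\min(f_0,f_1)+|f_0-t_0|+|f_1-t_1| .$$
By (A2), one of the $f_i$ therefore has norm $\lesssim T$ in $L^2(2B_1)$. In other words, $\int_{2B_1}(\chi-\sigma)^2g^2\,dm\lesssim T^2$ for some $\sigma\in\{0,1\}$.

Let $\theta$ be a cutoff for $(B_1,2B_1)$, and set
$$f=\sigma g+\theta(\chi-\sigma)g .$$
Then $f\in W$, $0\le f\le g$ and $\|\nabla f\|_2\lesssim1$. Also, $f=\chi g$ in $B_1$ and $f=\sigma g$ outside $2B_1$.

**Step 2: Lipschitz truncation.** Let $H$ be associated with $f$ by (F3). Since $\sum_i4^im(\{H>2^i\})\lesssim\|H\|_2^2\lesssim1$, there is $\lambda=2^i$, with $J\le i<2J$, such that $O=\{H>\lambda\}$ satisfies $\lambda^2m(O)\lesssim1/J$. We add the exceptional null set of (F3) to $O$.

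Extend the restriction of $f$ to $\mathbb X\setminus O$ to a $2\lambda$-Lipschitz function $\tilde f$ on $\mathbb X$. With $t=1/(2M)$, put
$$v=\min\{(\tilde f-t)_+,\,t\}.$$
This function is bounded and Lipschitz, and it vanishes outside a set of finite measure. Hence $v\in W$. Almost everywhere off $O$, we have $\nabla v=\mathbf 1_{\{t<f<2t\}}\nabla f$. By (7.4), $m(E\cap\{g>t\})\lesssim\varepsilon^2$. Therefore
$$\int_O(v^2+|\nabla v|^2)\,dm\lesssim\frac1J,\qquad\int_{E\setminus O}|\nabla v|^2\,dm\lesssim\lambda^2\varepsilon^2\le\frac1J. \tag{7.5}$$

**Step 3: testing.** On $Z\setminus O$ we have $v=0$, and hence $\nabla v=0$ a.e. So (7.2) and (7.5) give $a(v,g)\lesssim J^{-1/2}$.

In the integral that defines $a(v,g)$, the contribution of $O\cup E$ is $\lesssim J^{-1/2}$ in absolute value, by (7.5). The same holds for the rest of $2B_1\setminus B_1$, by (7.3). At all other points, $f$ equals $0$ or $g$. There $\nabla v$ equals $0$ or $\nabla g$ a.e., so that $\mathcal A\nabla v\cdot\nabla g\gtrsim|\nabla v|^2$. Together with (7.5), this gives
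$$\int_{B_0}|\nabla v|^2\,dm\lesssim J^{-1/2}.$$

On the other hand, $v=0$ on $Z\setminus O$ and $v=t$ on $Z'\setminus(O\cup E)$. For large $J$, both sets have measure at least $1/(2M)$. This contradicts (A2) in $B_0$ once $J$ is large enough. ∎

## 8. From doubling to the geometry

**Lemma 8.1.** *If $(D_\alpha)$ holds for one $\alpha>2$, then (C1) holds.*

*Proof.* If a boundary ball $B$ has radius $r<\operatorname{diam}\Omega/(8\alpha)$, there is a source that vanishes in $4\alpha B$. Apply Corollary 4.6 to $2B$.

If $\Omega$ is bounded, the remaining radii are comparable to $\operatorname{diam}\Omega$. Cover $\Gamma$ by finitely many boundary balls of radius $\operatorname{diam}\Omega/(16\alpha)$. Each remaining $B$ contains one of them. By (2.2), $\operatorname{cap}(B)$ is then bounded below and $\operatorname{cap}(2B)$ is bounded above. ∎

For bounded $\Omega$, the constant in (C1) thus also depends on these finitely many capacities. Apart from this, the proof of Theorem 1.1 is quantitative.

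**Lemma 8.2.** *Assume $(D_\alpha)$, and let $A=4\alpha$ and $\eta\le\eta_0$. There is $c>0$ with the following property. Let $P=B(x,s)$, $\xi$, $R$, $r$ and $\Lambda$ be as in (C2). Let $g$ be the potential of $\mathbf 1_Z$, where $Z=P^\flat\cap\frac1{100}P$. If*
$$S(B(\xi,R/A))\ge\gamma R^2 \tag{8.3}$$
*for some $\gamma>0$, then an $\eta$-chain of length $\lesssim_{\Lambda,\gamma}1$ joins $P$ to a $c$-corkscrew for $B(\xi,r)$.*

*Proof.* The source vanishes in $B(\xi,R/2)$. By Corollary 4.6, $S$ is doubling on the balls centered at $\xi$ of radius at most $R/A$, with a constant independent of $\Lambda$ and $\gamma$.

Let $\rho=r/(2A)$. Lemma 5.5 with $N=1$ gives an $\eta^2$-clear ball $P'\subset B(\xi,2\rho)$, of radius $s'\le\rho$, such that
$$\frac{s'}\rho\,\ell(g,P')\gtrsim S(B(\xi,\rho))\gtrsim S(B(\xi,2\rho))\ge\ell(g,P'). \tag{8.4}$$
So $s'\gtrsim\rho$. Hence $P'$ is a $c$-corkscrew for $B(\xi,r)$, with $c$ independent of $\Lambda$ and $\gamma$. By (8.3) and the doubling of $S$, we also have $\ell(g,P')\gtrsim_\Lambda\gamma R^2$.

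Let $B_0=B(x,3R)$. After rescaling the space and the measure, we may assume that $B_0$ has radius $1$ and measure $1$.

By (2.2), there is $\kappa_0\gtrsim_\Lambda1$ such that, if $\kappa(B_0)\le\kappa_0$, every ball in $B_0$ with radius between $\min(s,s')$ and $R$ is $\eta$-clear. In that case we join $P$ to $P'$ by adjusting the radius and then moving along a geodesic.

Suppose now that $\kappa(B_0)>\kappa_0$. Then $\|\nabla g_j\|_2\lesssim_\Lambda1$ by (4.2), and $g_j$ satisfies (7.2) by (4.3). For large $j$, the set
$$Z'=P'^\flat\cap\{g_j\ge\ell(g,P')/2\}$$
fills at least a fifth of $\frac12P'$. Apply Lemma 7.1 to $g_j$, with $M\lesssim_{\Lambda,\gamma}1$ and $\varepsilon=\min(\varepsilon_0,s/2,s'/2)$. By Lemma 5.1, chains of bounded length join $P'$ to $B(y_0,\varepsilon)$ and $P$ to $B(y_{k+1},\varepsilon)$. The balls $B(y_i,\varepsilon)$ complete the chain. ∎

**End of the proof of Theorem 1.1.** Clearly (d) implies (c) and (b) implies (a). It remains to show that (a) implies (d).

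Assume (a). Lemma 8.1 gives (C1). Use Lemma 8.2 with $\alpha=3$, so that $A=12$. It suffices to verify (8.3) with $\gamma\gtrsim_\Lambda1$.

Let $z(t)$, $0\le t\le R$, be a geodesic from $x$ to $\xi$, parametrized by arclength. Let $t_1$ be the first $t\ge s/4$ such that $\operatorname{dist}(z(t),\Gamma)\le s/100$. We claim that the balls $B(z(t),s/100)$, $0\le t\le t_1$, are $\eta$-clear. For $t\le s/4$ this follows from Lemma 5.1. If $t_1>s/4$, the balls with $s/4\le t\le t_1$ have a connected union that misses $\Gamma$. The first of them is $\eta$-clear and so meets $\Omega$. Hence they all lie in $\Omega$, which proves the claim.

By both parts of Lemma 5.2, the level of $g$ on the last ball is $\gtrsim_\Lambda R^2$. Choose $\zeta\in\Gamma$ with $d(\zeta,z(t_1))\le s/100$, and put $B'=B(\zeta,s/50)$. Then $S(B')\gtrsim_\Lambda R^2$, and $4B'$ does not meet $Z$. Moreover,
$$2B'\subset B(\xi,R-s/5),\qquad Z\cap B(\xi,R-s/100)=\emptyset .$$

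Let $\alpha'=2+1/(3\Lambda)$. Since $s\ge R/\Lambda$, we have $\alpha'(R-s/5)/2\le R-s/30$. So $(D_{\alpha'})$ applies, for poles in $Z$, to all balls centered at $\xi$ of radius at most $(R-s/5)/2$. With $B''=B(\xi,R/(2A))$, Lemma 4.5 gives
$$\operatorname{cap}(B')\,R^2\lesssim_\Lambda\nu(2B')\lesssim_\Lambda\nu(B'')\lesssim\operatorname{cap}(B'')\,S(B(\xi,R/A)).$$
Finally, $\operatorname{cap}(B'')\lesssim_\Lambda\operatorname{cap}(B')$ by (2.2) and (C1). This proves (8.3), and hence (C2). ∎

## 9. Doubling for one value of $\alpha$

In this section $\mathbb X=\mathbb R^n$, and we prove Theorem 1.2.

**Proof that (a) implies (b).** Let $A=4\alpha$ and $\eta\le\eta_0$. Lemma 8.1 gives (C1). If $P$ $\Lambda$-approaches $\xi$, then Lemma 5.2 gives (8.3) with $\gamma\gtrsim_\Lambda1$. So (C3)(i) follows from Lemma 8.2.

For (C3)(ii), let $B_0=B(\xi,R_0/A)$. Since $R_0<\operatorname{diam}\Omega$, there is a source that vanishes in $2\alpha B_0$. Normalize so that $B_0$ has radius $1$, $m(B_0)=1$ and $S(B_0)=1$.

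Let $\rho=1/(100A)$. As in (8.4), Corollary 4.6 and Lemma 5.5 give a set $Z'\subset B(\xi,2\rho)$, with $m(Z')\gtrsim1$, on which $g\gtrsim1$. Put $Z=B_0\setminus\frac14B_0$. Let $\theta$ be a cutoff for $(\frac12B_0,\frac34B_0)$, and $\theta'$ a cutoff for $(\frac14B_0,\frac12B_0)$.

By Caccioppoli's inequality, $\|\nabla(\theta g)\|_2\lesssim1$. For $0\le v\in W$,
$$a(v,\theta g)=a(\theta'v,g)+a((1-\theta')v,\theta g).$$
The first term is nonpositive, and the second is an integral over $Z$. Hence $\theta g$ satisfies (7.2).

Apply Lemma 7.1 with $\eta^2$ in place of $\eta$ and with $\varepsilon=\min(\varepsilon_0,\rho)$. The ball $P=B(y_k,\varepsilon)$ is $\eta^2$-clear, and $R=d(y_k,\xi)$ lies in $[\frac15,2]$. A chain of bounded length joins $P$ to $B(y_0,\varepsilon)\subset B(\xi,3\rho)\subset B(\xi,R/A)$. This is (C3)(ii). ∎

For the converse, fix $\eta\le\eta_0$ such that (C3) holds. By (2.2), we may take $\eta$ so small that any ball of radius at least $s/(4A)$ inside an $\eta^2$-clear ball of radius $s$ is $\eta$-clear. The new difficulty is that a clear ball may lie in a nearly closed room, as in 3.4. In that case the maximum principle takes the place of a chain.

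**Lemma 9.1.** *For every $M\ge1$ there is $\lambda$ with the following property. Let $P=B(y,s)$ be $\eta^2$-clear, and let $h=0$ in $\lambda P$. If $\zeta\in\Gamma$, $d(\zeta,y)\le Ms$ and $s/M\le r\le Ms$, then $B(\zeta,r)$ has a $c$-corkscrew $P'$ with $\ell(g,P')\gtrsim_M\ell(g,P)$.*

*Proof.* All bounds in this proof may depend on $M$. If $\overline P$ misses $\Gamma$, then $P\subset\Omega$, and a chain of bounded length joins $P$ to $B(y,\operatorname{dist}(y,\Gamma))$. Replacing $P$ by this ball and $M$ by $M^2$, we may assume that there is a point $\xi\in\overline P\cap\Gamma$.

Put $T=10AMs$ and $\rho=s/(2A)$. It suffices to find an $\eta^2$-clear ball $Q=B(x,t)$ that is joined to a ball inside $2P$ by an $\eta$-chain of bounded length, and that satisfies
$$T\le d(x,y)\lesssim s,\qquad s\lesssim t\le\tfrac23d(x,y),\qquad\ell(g,Q)\gtrsim\ell(g,P). \tag{9.2}$$
Indeed, we then have $d(x,\zeta)\ge\frac9{10}d(x,y)\ge t$ and $2P\subset B(\zeta,d(x,\zeta)/A)$. So $Q$ approaches $\zeta$ with a bounded constant, and we conclude by (C3)(i) and Lemma 5.2(i).

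Let $V$ be the component containing $P$ of the open set $\{z:\operatorname{dist}(z,\overline P\cup\Gamma)<\rho/2\}$.

**Case 1: $V\not\subset B(y,3T)$.** Since $V$ is a connected union of balls of radius $\rho/2$ centered in $\overline P\cup\Gamma$, there are $\xi_1,\dots,\xi_k\in\Gamma\setminus\overline P$ with
$$d(\xi_1,y)<s+\rho,\qquad d(\xi_i,\xi_{i+1})<\rho,\qquad d(\xi_k,y)\ge2T .$$
For a shortest such sequence, $k\lesssim1$ and all the points lie in $B(y,3T)$. Note that $d(y,\xi_i)/A\ge2\rho$ for every $i$.

The set $P\cap B(\xi_1,2\rho)$ contains a ball of radius $\rho/2$. By the choice of $\eta$, a chain inside $P$ leads to that ball. So $P$ approaches $\xi_1$.

If $P$ approaches $\xi_i$, then (C3)(i) joins it to a $c$-corkscrew for $B(\xi_i,\rho)$. This corkscrew lies in $B(\xi_{i+1},2\rho)$, so $P$ approaches $\xi_{i+1}$. After $k$ steps, a chain of bounded length joins $P$ to a $c$-corkscrew $Q$ for $B(\xi_k,\rho)$. This ball satisfies (9.2), by Lemma 5.2(i).

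**Case 2: $V\subset B(y,3T)$.** Let $F$ be the unbounded component of $\mathbb R^n\setminus V$, and let $\widehat V=\mathbb R^n\setminus F$. This set is open and connected, and $V\subset\widehat V\subset B(y,3T)$.

The space $\mathbb R^n$ is unicoherent: two closed connected sets that cover it have a connected intersection. Hence $\Sigma=\partial\widehat V$ is connected. Also $\Sigma\subset\partial V$, so $\operatorname{dist}(\Sigma,\Gamma)\ge\rho/2$.

If $\lambda$ is large, the maximum principle gives $\max_\Sigma g\ge\ell(g,P)>0$. It follows that $\Sigma\subset\Omega$. By Harnack's inequality along $\Sigma$, we have $g\ge\tau$ near $\Sigma$ for some $\tau\gtrsim\ell(g,P)$. Define
$$u=\min(g,\tau)\ \text{ in }\Omega\cap\widehat V,\qquad u=\tau\ \text{ in }\Omega\setminus\widehat V .$$
The two formulas agree near $\Sigma$, so $u$ is a supersolution in $\Omega$.

The source lies in $\Omega\setminus\lambda P$, so $8\Lambda_0T<\operatorname{diam}\Omega$ if $\lambda$ is large. By (C3)(ii), some ball $Q=B(x,t)$ $\Lambda_0$-approaches $\xi$, with
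$$8T\le d(x,\xi)\le8\Lambda_0T,\qquad t\le d(x,\xi)/2 .$$
This ball misses $\widehat V$, so $\ell(u,Q)=\tau$. By (C3)(i), a chain of bounded length joins $Q$ to a ball $Q'\subset B(\xi,\rho/2)\subset V\cap2P$. Apply Lemma 5.2(i) along this chain, once to $g$ and once to $u$:
$$\ell(g,Q)\gtrsim\ell(g,Q')\ge\ell(u,Q')\gtrsim\ell(u,Q)=\tau .$$
So (9.2) holds in this case too. ∎

**Proof that (b) implies (a).** We first check (6.2). If $\operatorname{dist}(y,\Gamma)\ge2s$, then $2P\subset\Omega$ and we take $P'=2P$. Otherwise we apply Lemma 9.1 with $\zeta$ a nearest boundary point, $r=2s/c$ and $M=2/c$.

So Lemma 6.1 is available. Applying Lemma 9.1 to the ball that it provides, we find $\alpha_0\ge4$ such that $S(B)\lesssim S(\frac12B)$ for every boundary ball with $h=0$ in $\alpha_0B$.

Let $X\in\Omega\setminus5\alpha_0B$, and let $h$ be the normalized indicator of a very small ball around $X$. By Lemma 4.5 and (C1),
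$$\nu(2B)\lesssim\operatorname{cap}(2B)\,S(4B)\lesssim\operatorname{cap}(\tfrac12B)\,S(\tfrac12B)\lesssim\nu(B).$$
Since $\nu\approx\omega^X$, this is $(D_{5\alpha_0})$. ∎

**Proof of the last assertion of Theorem 1.2.** Suppose that $\Gamma$ is connected and $\operatorname{diam}\Gamma=\operatorname{diam}\Omega$. We deduce (C2) from (C3).

Let $P$, $\xi$, $r$ and $\Lambda$ be as in (C2). Follow the proof of Lemma 9.1 with $M=\Lambda$ and with the given point $\xi$ as $\zeta$. In Case 1, the construction does not use the potential. It yields a chain of bounded length from $P$ to a $c$-corkscrew for $B(\xi,r)$, as required.

Since $\Gamma$ is connected, $\Gamma\subset V$. So Case 2 occurs only if $\Omega$ is bounded and $s,r\gtrsim_\Lambda\operatorname{diam}\Omega$. By both parts of (C3), with $R_0=r/3$, the ball $B(\xi,r)$ has a $c/(3\Lambda_0)$-corkscrew $P'$.

The measure of $\{y\in\Omega:\operatorname{dist}(y,\Gamma)<\varepsilon\}$ tends to $0$ with $\varepsilon$. So, for some small $\varepsilon$ depending only on $\Omega$ and $\Lambda$, both $P^\flat$ and $P'^\flat$ contain a point at distance at least $\varepsilon$ from $\Gamma$. By compactness and the connectedness of $\Omega$, the balls of radius $\varepsilon$ around any two such points are joined by a chain of balls in $\Omega$ whose length depends only on $\Omega$ and $\varepsilon$. Lemma 5.1 connects the two ends to $P$ and $P'$. Thus (C2) holds, and Theorem 1.1 applies. ∎
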